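\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\Ca}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\arcosh}{arcosh}

\title[Willmore minimizers with free topology]
{Willmore minimizers with small isoperimetric ratio and free topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize the Willmore energy among closed surfaces in $\R^3$ with given isoperimetric ratio $\sigma$, leaving the genus free. We prove that $\W\ge 8\pi-C\sigma^2$ with a universal constant, that the exponent is optimal, and that the genus $g$ of minimizers is comparable to $|\log\sigma|$ as $\sigma\to0$. The minimizers consist of two sheets joined by $g+1$ catenoids. If the genus is prescribed with $g\sim t|\log\sigma|$, a phase transition occurs. For small $t$ the necks equidistribute and we compute the energy to leading order, while for larger $t$ the symmetry is broken. The blowup analysis uses neither a bound on the total curvature nor the Euler Lagrange equation.
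\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma\subset\R^3$ be a closed, smoothly embedded surface which bounds the region $\Omega$. Its isoperimetric ratio and its Willmore energy are
$$
\sigma(\Sigma)=6\sqrt\pi\,\frac{|\Omega|}{|\Sigma|^{3/2}}\in(0,1]
\qquad\mbox{and}\qquad
\W(\Sigma)=\frac14\int_\Sigma|\vec H|^2 .
$$
Denote by $\beta_g(\sigma)$ the infimum of $\W$ among connected surfaces of genus $g$ and ratio $\sigma\in(0,1)$. It is attained and is less than $8\pi$. This is due to Schygulla \cite{Schy} for $g=0$, and to Kusner and McGrath \cite{KM} in general, following \cite{KMR,MS,Scha}. As $\sigma\to0$, Schygulla's minimizers converge to a double sphere. Kuwert and Li \cite{KL} proved that the two sheets are joined by a catenoid and compared the scales involved; for the axially symmetric class see \cite{Me}. Recently Scharrer, Schlierf and West \cite{SSW} classified the bubbles for every fixed genus $g$, finding $g+1$ catenoids.

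These analyses fix the genus, and with it a bound for $\int|A|^2=4\W+8\pi(g-1)$. They leave open how small the energy of a surface with given ratio can be, and which topology is the best one. We therefore consider
$$
\beta(\sigma)=\inf_{g\ge0}\beta_g(\sigma).
$$
The least Willmore energy in genus $g$ tends to $8\pi$ as $g\to\infty$, by Kuwert, Li and Sch\"atzle \cite{KLS}. Hence $\beta(\sigma)$ is attained. Our main result describes the minimizers for small $\sigma$.

\begin{thm}\label{main}
There is a universal constant $C$ such that every closed embedded surface in $\R^3$, of any genus, satisfies
\begin{equation}\label{ineq}
\W(\Sigma)\ge 8\pi-C\,\sigma(\Sigma)^2 .
\end{equation}
Let $\Sigma_k$ be minimizers for $\beta(\sigma_k)$, $\sigma_k\to0$, and let $g_k$ be their genus. After scaling, translating and passing to a subsequence, we have the following.
\begin{itemize}
\item[(1)] The limit $D=\lim\,(8\pi-\W(\Sigma_k))/\sigma_k^2$ exists, and
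$$
0.47\,\pi<\frac{16\pi}{9(1+4\log2)}\le D\le\frac{16\pi}{27}<0.6\,\pi .
$$
\item[(2)] $(g_k+1)/|\log\sigma_k|$ converges to a number $t\in(0,\infty)$.
\item[(3)] $\Sigma_k$ converges to the unit sphere with multiplicity two. The radial thickness of $\Omega_k$, divided by $2\sqrt2\,\sigma_k/3$, converges in $L^1(\Sp^2)$ to a continuous function $u>0$ with mean value one.
\item[(4)] The two sheets are joined by exactly $g_k+1$ necks, lying over points $y_k^i\in\Sp^2$. When scaled by $1/\tau_k^i$, where
$$
\tau^i_k=\frac{\sqrt2}{3}\,u(y_k^i)\,\frac{\sigma_k}{|\log\sigma_k|},
$$
they converge up to rigid motions, and uniformly in $i$, to the catenoid of waist radius one. The measures $(g_k+1)^{-1}\sum_i\delta_{y_k^i}$ converge to a measure $\omega$ without atoms.
\item[(5)] $\omega$ is not the uniform distribution on $\Sp^2$.
\end{itemize}
\end{thm}

Surfaces converge here as varifolds and locally in Hausdorff distance. By (1) the exponent in \eqref{ineq} is optimal. By (2) every minimizer with small $\sigma$ satisfies $c|\log\sigma|\le g\le C|\log\sigma|$. The logarithm is also the critical size for a prescribed genus.

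\begin{thm}\label{phase}
Let $\Sigma_k$ be minimizers for $\beta_{g_k}(\sigma_k)$, where $\sigma_k\to0$ and $(g_k+1)/|\log\sigma_k|\to t\in[0,\infty]$. Normalize, pass to a subsequence and define $D$ as above.
\begin{itemize}
\item[(a)] If $0<t<\infty$, then {\rm(3)} and {\rm(4)} hold, and
$$
D\ge\Psi(t):=\frac{64\pi}{9}\,\frac{t}{t^2+(16\log2-4)\,t+16}.
$$
\item[(b)] If $0<t<4\sqrt6-8=1.79\ldots$, then $D=\frac\pi9\,t(4-t)$, $u\equiv1$, and $\omega$ is uniform.
\item[(c)] If $2.3\le t<\infty$, then $D>\frac\pi9\,t(4-t)$, and $\omega$ is not uniform.
\item[(d)] If $t=0$ or $t=\infty$, then $D=0$. For $t=\infty$ there is a circle in $\Sp^2$ such that the part of $\Sigma_k$ outside any fixed neighborhood of it has genus $O(|\log\sigma_k|)=o(g_k)$.
\end{itemize}
\end{thm}

We do not determine the exact transition point, nor the exact value of $D$ in Theorem \ref{main}. The lower bound there is $\Psi(4)$. It comes from about $4|\log\sigma|$ necks on a great circle, and it may well be sharp.

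Since the total curvature is unbounded, we do not parametrize the surfaces globally. We project them radially and use the first variation formula. Its horizontal part says that the sum of the squared complex slopes of the sheets, a Hopf differential, is almost holomorphic. Its vertical part says the same about the sum of the slopes. As there are only two sheets, this controls each slope down to the scale of the necks, and it keeps the necks apart. In the limit the necks become a source term in an equation for the thickness, as in the homogenization of perforated domains by Cioranescu and Murat \cite{CM}. The use of singular integrals in the first variation goes back to Allard \cite{Al86}. Lemma \ref{zeros} is a second order version of the inequality of Li and Yau \cite{LY}. Our comparison surfaces follow the gluing scheme of \cite{KM}, which is based on the linearized doubling of Kapouleas \cite{Ka}.

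In the model of Canham and Helfrich for lipid vesicles, $\sigma$ is the reduced volume and the double spheres are called stomatocytes, see \cite{SBL}. Minimizing over all genera corresponds to vanishing spontaneous curvature and vanishing Gaussian modulus. In simulations of vesicles of higher genus, Noguchi \cite{No} observed that the $g+1$ pores spread over the whole surface at low reduced volume, and line up on a circle at higher reduced volume. Theorem \ref{phase} proves an asymptotic form of this dichotomy.

\section{Bubble Limits for $\sigma_k\to0$ and Arbitrary Genus}

Up to and including Lemma \ref{zeros}, $\Sigma_k=\partial\Omega_k$ is any sequence of closed, connected, embedded surfaces with
$$
\W(\Sigma_k)\le8\pi\qquad\mbox{and}\qquad\sigma_k=\sigma(\Sigma_k)\to0 .
$$
We scale to area $8\pi$ and put the origin within distance $\sigma_k^2$ of the barycenter of $\Sigma_k$. By Fubini's theorem we can arrange that the position vector is tangent to $\Sigma_k$ only on a null set. We mostly drop the index $k$, and pass to subsequences without notice. We write $A\les B$ if $A\le CB$ for large $k$, and $A\ll B$ if $A/B\to0$.

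\begin{lem}
$\Sigma_k$ converges to $2\,\Sp^2$ as a varifold, and to $\Sp^2$ in Hausdorff distance.
\end{lem}

\begin{proof}
We argue as in \cite{Schy}. Simon's monotonicity formula \cite{Si} bounds the diameter and the area ratios. By \cite{Al72} there is an integral limit varifold with energy at most $8\pi$. As $|\Omega_k|\to0$, its multiplicity is even by Theorem \ref{white}. Half of it is an integral varifold with energy at most $4\pi$, hence a round sphere \cite{KLS}, and the normalization identifies this sphere. In particular no energy remains away from $\Sp^2$. The monotonicity formula then gives Hausdorff convergence.
\end{proof}

We identify $\R^3\setminus\{0\}$ with $\Sp^2\times\R$ by $x=e^zy$. From now on we use the product metric, which is conformal to the Euclidean one. Let $\mu$ be the area measure of $\Sigma$. Let $n=n'+\nu\,\partial_z$ be the exterior normal, with $n'$ horizontal, and let $Hn$ be the mean curvature vector. Conformal invariance gives $\W=\int(\frac14H^2+\nu^2)\,d\mu$. For functions $\varphi$ on $\Sp^2$ we have
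\begin{equation}\label{lap}
\Delta_\Sigma z=H\nu,\qquad|\nabla^\Sigma z|=|n'|,\qquad
\Delta_\Sigma\varphi=\Delta\varphi-\nabla^2\varphi(n',n')+H\,n'\cdot\nabla\varphi .
\end{equation}
Let $P$ be the projection to $\Sp^2$. We denote geodesic discs by $D_r(y)$ and put $Z_r(y)=\Sigma\cap P^{-1}(D_r(y))$. For a function $v$ on $\Sigma$, the measure $P_*(v\mu)$ has the density
$$
[v](y)=\sum_{x\in\Sigma,\;P(x)=y}\frac{v(x)}{|\nu(x)|}.
$$
Almost everywhere $[\nu]=0$, and $[|\nu|]$ is the number of points in the fiber, which is even. We put
$$
\theta=\tfrac12[1+\nu^2]=[|\nu|]+\tfrac12[(1-|\nu|)^2],\qquad
T=[\,n'\otimes n'-\tfrac12|n'|^2{\rm Id}\,].
$$
The first variation formula for vector fields on $\Sp^2$, and the identity $\int|n'|^2d\mu=-\int zH\nu\,d\mu$, yield
\begin{align}
\dv T&=\nabla\theta-[Hn'],\label{stress}\\
\W-8\pi&=\int_{\Sp^2}(\theta-2)+\frac14\int H^2\,d\mu+\frac12\int zH\nu\,d\mu .\label{energy}
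\end{align}
Our basic parameters are
$$
\ve^2=\int(z^2+H^2)\,d\mu,\qquad L=|\log\ve|,\qquad\rho=L^{-8}.
$$
Since $\int\nu^2d\mu\to8\pi$, we have $\ve\to0$. Thus the curvature term in the Michael Simon Sobolev inequality can be absorbed. Moser iteration then gives, for $x\in\Sigma$ and $r\le1$,
\begin{equation}\label{moser}
|v(x)|\les r^{-2}\int_{B_r(x)}|v|\,d\mu+r\,\|\Delta_\Sigma v\|_{L^2(\mu)} .
\end{equation}
In particular $|z|\les\ve$ on $\Sigma$ and on $\Omega$. It follows that $\sigma\les\ve$, and $\mu(Z_r)\les r^2$ for $r\ge\ve$. Note also that $\int|n'|^2d\mu\le\ve^2$.

Next we define a middle surface. Fix a smooth cutoff function $\chi\ge0$ with support in $[0,1)$ and $\chi=1$ on $[0,\frac12]$. Let $\chi_{y,r}$ be the multiple of $\chi(\dist(\cdot,y)/r)$ with integral one on $\Sp^2$, and put $\lan v\ran_{y,r}=\int v\,\chi_{y,r}\,d\mu$. By \eqref{lap},
$$
\Delta_y\lan1\ran_{y,\rho}=O(\ve^2\rho^{-4}),\qquad
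\Delta_y\lan z\ran_{y,\rho}=\lan H\nu\ran_{y,\rho}+O(\ve^3\rho^{-4}).
$$
Hence $\lan1\ran_{y,\rho}=c_0+O(\ve^2\rho^{-4})$, where $c_0=\mu(\Sigma)/4\pi\to2$. We set
$$
f(y)=c_0^{-1}\lan z\ran_{y,\rho}+c,\qquad w=z-f,
$$
where $|c|\le\ve^3$ is chosen so that $0$ is a regular value of $w$ on $\Sigma$. Then $\lan z-f(y)\ran_{y,\rho}=O(\ve^2)$, and
\begin{equation}\label{festimates}
|\nabla^jf|\les\ve\rho^{-j},\qquad
\|f\|_{W^{2,2}(\Sp^2)}+\|\nabla f\|_{L^4(\mu)}+\|\Delta_\Sigma w\|_{L^2(\mu)}\les\ve .
\end{equation}
Indeed $\lan H\nu\ran^2\les\lan H^2\ran$, so Fubini's theorem bounds $\Delta f$ in $L^2(\Sp^2)$ and in $L^2(\mu)$. By \eqref{lap}, $\Delta_\Sigma f-\Delta f=o(\ve)$ in $L^2(\mu)$. The $L^4$ bound passes from $\Sp^2$ to $\mu$ because $\nabla f$ oscillates by $O(\ve)$ on discs of radius $\rho^2$.

The slope relative to the middle surface is $p=n'+\nu\nabla f$. One computes $|p|\le|\nabla^\Sigma w|\le2|p|$, and the horizontal part of $\nabla^\Sigma w$ is $-\nu p+O(|n'|^2|\nabla f|)$. Let $1_\pm$ be the characteristic function of $\{\pm w>0\}$. Let $U_\pm(y)$ be the length of the fiber of $\Omega\cap\{\pm w>0\}$ over $y$, and let
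$$
m=P_*\big(|\nabla^\Sigma w|\,\mathcal H^1\llcorner(\Sigma\cap\{w=0\})\big)
$$
be the flux through the middle surface. We apply the divergence theorem in $\Omega$ to fields $X+(X\cdot\nabla f)\partial_z$, and on $\Sigma$ to $\varphi\nabla^\Sigma w$. This gives
\begin{equation}\label{divcurl}
\nabla U_\pm=-[1_\pm p],\qquad
\int1_\pm\big(\nabla^\Sigma w\cdot\nabla^\Sigma\varphi+\varphi\,\Delta_\Sigma w\big)\,d\mu=\mp\int\varphi\,dm .
\end{equation}

Now let $\lambda$ be the smallest number $\lambda\ge\ve/L$ such that
\begin{equation}\label{lambda}
\frac1r\int_{Z_r(y)}|n'|\,d\mu\le a(r):=\lambda\,(1+Lr^{1/4})
\qquad\mbox{for all $y\in\Sp^2$ and $r\ge\lambda$}.
\end{equation}
Clearly $\lambda\les\ve$. We have $a(r)\ge\ve r^{1/4}$, and $a(r)/\lambda\to1$ for $r\les\rho$. The aim of Section 3 is to prove $\lambda\les\ve/L$. Finally we put
$$
M(y,r)=\lan|w|\ran_{y,r},\qquad G(y,r)=\sup_{Z_r(y)}|w|,
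$$
and let $s(y)$ be the smallest $s\ge\lambda$ such that $G(y,r)\le r$ for all $r\ge s$. Then $s(y)\les\ve$, and $G(y,s(y))=s(y)$ if $s(y)>\lambda$.

To compare two scales $\lambda\le r\le r'\le1$, let $\gamma$ be the radial solution of $\Delta\gamma=\chi_{y,r'}-\chi_{y,r}$ with support in $D_{r'}(y)$. With $d=\dist(\cdot,y)$ we have
$$
\gamma=\frac1{2\pi}\log_+\frac{r'}{r+d}+O(1),\qquad|\nabla^j\gamma|\les(r+d)^{-j}\quad(j=1,2).
$$
For $\lambda\le\ell\le2$ we have $\ell^{-2}\int_{Z_\ell}|n'|^2\le\min(a(\ell)/\ell,\ve^2/\ell^2)\les\lambda/\ell$, and therefore also $\ell^{-1}\int_{Z_\ell}|H||n'|\les\lambda/\ell$. So \eqref{lap} gives
\begin{equation}\label{scales}
\lan v\ran_{y,r'}-\lan v\ran_{y,r}=\int\gamma\,\Delta_\Sigma v
+O\Big(\sum_\ell\frac\lambda\ell\,\sup_{Z_\ell(y)}|v|\Big),
\end{equation}
where the sum is over $\ell=2^jr\in[r,2r']$.

\begin{lem}\label{basic}
The following hold uniformly in $y$.
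\begin{itemize}
\item[(a)] $\lan1\ran_{y,r}=2+o(1)+O(\lambda/r)$ for $\lambda\le r\le1$.
\item[(b)] For $\lambda\le r\les1$ and $b>0$ we have $\mu(Z_r)\les r^2$, $\|\nabla f\|_{L^2(Z_r)}\les\ve r^{1/2}$ and
$$
\frac1r\int_{Z_r}|p|\,d\mu+m(D_r)+\frac1b\int_{Z_r\cap\{|w|\le b\}}|p|^2\,d\mu\les a(r).
$$
\item[(c)] $|M(y,r')-M(y,r)|\les\lambda\log(r'/r)+a(r')$ for $s(y)\le r\le r'\le1$.
\item[(d)] For $s(y)\le r\le r'\les\rho$ we have $G(y,r)\les s(y)+\lambda\log(r/s(y))$ and
\begin{equation}\label{jensen}
M(y,r')=M(y,r)+\frac1\pi\int\log_+\frac{r'}{r+d}\;dm+O(\lambda).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
For (a) take $v=1$ in \eqref{scales} and compare with the scale $\rho$. This gives the area bound in (b). The bounds for $\nabla f$ and $\int|p|$ then follow from \eqref{festimates} and \eqref{lambda}. For the other two terms let $\varphi$ be a cutoff function for $D_r$ in $D_{2r}$. Insert it in \eqref{divcurl}, and test $\Delta_\Sigma w$ with $\varphi$ times the truncation of $w$ at height $b$.

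In (c) it suffices to treat $r'\le2r$ and to sum. Then the error in \eqref{scales} is $O(\lambda)$, and $|\int\gamma\,\Delta_\Sigma|w||\les r^{-1}\int_{Z_{2r}}|p|$. The bound for $G$ follows from (c) and \eqref{moser}. With this bound the error in \eqref{scales} is $O(\lambda)$ for all $r'\les\rho$. Finally $\int\gamma\,\Delta_\Sigma|w|=2\int\gamma\,dm+O(\ve\rho)$, which proves \eqref{jensen}.
\end{proof}

\begin{lem}\label{bubble}
Let $y_k\in\Sp^2$ and $s=s(y_k)$. Rescale $\Sigma_k$ by $1/s$ about $(y_k,f(y_k))$. A subsequence converges to a stationary varifold $V$ in $\R^3$ of density two at infinity, and one of the following holds.
\begin{itemize}
\item[(a)] $V$ is the sum of the planes $x_3=\pm b$, where $0\le b\le1$, and $b=1$ if $s>\lambda$. Moreover $m(D_{Rs}(y_k))=o(s)$ for all $R$.
\item[(b)] $V$ is a smooth, connected, nonflat, properly embedded minimal surface with multiplicity one. Moreover $s\les\lambda$, and $m(D_{R\lambda}(y_k))\ge\lambda/R$ for some $R$.
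\end{itemize}
\end{lem}

\begin{proof}
The limit is a stationary integral varifold, and the supports converge by monotonicity. The function $w/s$ converges to $x_3$. By the definition of $s$, no mass escapes vertically, and $|x_3|\le R$ on the part of $V$ in the vertical cylinder of radius $R\ge1$. By \eqref{lambda} the integral of $|n'|$ over this part is at most $R\lim\lambda/s$. Thus any tangent cone at infinity is a horizontal plane, and it has multiplicity two by Lemma \ref{basic}(a).

If $V$ has a point of density two, it is a horizontal double plane. Otherwise its tangent cones are cones over geodesic nets \cite{AA} of density less than two. They are cycles mod $2$ by Theorem \ref{white}, so the nets have no vertices, and $V$ is smooth by \cite{Al72}. If it is disconnected, it consists of two horizontal planes. If $s\gg\lambda$, then $n'=0$ on $V$, so $V$ is flat.

Suppose $V$ consists of the planes $x_3=b_1$ and $x_3=b_2$. Apply \eqref{scales} with $v=z-f(y_k)$, $r=Rs$ and $r'=\rho$. We have $\int\gamma H\nu\,d\mu=O(\ve\rho)=o(\lambda)$. By Lemma \ref{basic}(d) and \eqref{festimates}, the error term is at most $C\lambda(1+\log R)/R+o(\lambda)$. Letting $k\to\infty$ and then $R\to\infty$ gives $b_1+b_2=0$. If $s>\lambda$, then $G(y_k,s)=s$ gives $b=1$.

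Finally, $2m/s$ converges after rescaling to the projection of the measure $\Delta_V|x_3|$. This measure vanishes in the flat case. In the other case it does not, since $V$ lies in no halfspace \cite{HM}.
\end{proof}

Let $0<\delta\le\delta_0$, where $\delta_0$ is small and fixed, and put $\psi=|n-\sgn(w)\partial_z|$. Thus $\psi^2=2(1-\sgn(w)\nu)\ge|n'|^2$. We distinguish three kinds of points $y$, writing $s=s(y)$.
\begin{itemize}
\item $y$ is \emph{collapsed} if $s=\lambda$, $|w|\le2\delta\lambda$ on $Z_{4\lambda}(y)$, and $|\int\chi_{y,2\lambda}\theta-2|\le\frac12$.
\item $y$ is \emph{separated} if two conditions hold. First, $||w|-bs|\le\delta^2s$ on $Z_{4s}(y)$ for some $b\in[\delta,1]$, with $b=1$ if $s>\lambda$. Second, there are conformal maps $\phi_\pm$ from the unit disc onto sets $S_\pm\subset Z_{4s}(y)\cap\{\pm w>0\}$, such that $\phi_\pm/3s$ is $2$-bi-Lipschitz, the images of the disc of radius $3/4$ cover $Z_{2s}(y)$, and $\int_{S_\pm}(|\nabla^\Sigma\nu|^2+s^{-2}\psi^2)\,d\mu\le\delta^2$.
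\item All other points are \emph{$\delta$-neck points}.
\end{itemize}
In case (a) of Lemma \ref{bubble}, $y_k$ is eventually collapsed if $b<\delta$ and separated if $b\ge\delta$. For the latter apply Theorem \ref{bizhou} to each sheet. By the Poincar\'e inequality, $\nu$ then tends to a constant $\pm1$ on each sheet. The signs are the right ones, since $[1_+\nu]=-[1_-\nu]$ equals $1$ where $(y,f(y))\in\Omega$ and $0$ elsewhere.

Arguing by contradiction, we obtain a constant $R_\delta$ such that for large $k$
\begin{equation}\label{neckpoint}
s(y)\le R_\delta\lambda\quad\mbox{and}\quad m(D_{R_\delta\lambda}(y))\ge\lambda/R_\delta
\qquad\mbox{for all $\delta$-neck points }y.
\end{equation}

\section{Estimates for the Slope without a Genus Bound}

We first bound the function $K=|\theta-2|+[\psi^4|p|^2]$. It measures how far $\Sigma$ is from two graphs with small slope.

\begin{lem}\label{defect}
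Let $\lambda\le r\les1$ and $a=a(r)$. The $\delta$-neck points in a disc $D_r$ are covered by at most $C_\delta\,a/\lambda$ discs of radius $C_\delta\lambda$. The integral of $K$ over the rest of $D_r$ is at most $C\delta^{1/2}\lambda^{1/2}a^{3/2}$ for large $k$, where $C$ is independent of $\delta$. In particular
\begin{equation}\label{Ktotal}
\int_{D_r}K\les\lambda^{1/2}a^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from \eqref{neckpoint} and Lemma \ref{basic}(b). Each of these discs contributes at most $C_\delta\lambda^2$ to the integral, so \eqref{Ktotal} follows from the second claim with $\delta=\delta_0$.

Let $y$ be separated. In the conformal charts, the equation $\Delta_\Sigma z=H\nu$ and interior estimates give
$$
s^{-2}\int_{\phi_\pm(\{|\zeta|<3/4\})}|n'|^4\,d\mu\les\Big(s^{-2}\int_{S_\pm}|n'|\,d\mu\Big)^4+\ve^4 .
$$
The term in brackets is $O(\min(\delta,\lambda/s))$. We may replace $|n'|$ by $\psi$ on the left. In fact, on the upper sheet $\psi^2\le2|n'|^2$ where $\nu\ge0$. The function $\min(1,(1-2\nu)_+)$ vanishes on most of the disc. So the $L^1$ Sobolev inequality bounds the area of $\{\nu<0\}$ by a constant times the area of $\{0<\nu<\frac12\}$ times $\int|\nabla^\Sigma\nu|^2$. The lower sheet is treated in the same way. On $D_{2s}(y)$ we have $[\sgn(w)\nu]=2$, which means $\theta-2=\frac18[\psi^4]$. Using $|\nabla f|^4\le\ve^3$, and $|w|\le2s$ on $Z_{4s}(y)$, we conclude that
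\begin{equation}\label{Ksep}
\int_{D_s(y)}K\les\int_{Z_{4s}(y)}\min\Big(\delta,\frac\lambda{|w|}\Big)^2|p|^2\,d\mu+\ve^3s^2 .
\end{equation}

Now let $y$ be collapsed, and put
$$
I=\int_{Z_{4\lambda}(y)}\big(|p|^2+|\nabla f||p|+\lambda H^2+\ve^{9/4}\big)\,d\mu .
$$
We work in conformal coordinates and regard $q=\nabla f(y)$ as a constant vector. By \eqref{festimates} we have $n'=-\nu q+O(|p|+\ve^{3/2})$. Therefore $T=\theta\,(q\otimes q)^\circ+T'$ with $\int|T'|\les I$, where $\circ$ denotes the tracefree part. Equation \eqref{stress} becomes
$$
\big({\rm Id}-(q\otimes q)^\circ\big)\nabla\theta=\dv T'+F,\qquad\lambda\int|F|\les I .
$$
Let $c=\int\chi_{y,2\lambda}\theta$. By Lemma \ref{dbar}, for each $b>0$ the subset of $D_{2\lambda}(y)$ where $|\theta-c|>b$ has measure $O(I/b)$. Moreover $\theta$ differs from the integer $[|\nu|]$ by $O(I)$ in $L^1$. Taking for $b$ a large multiple of $I/\lambda^2$, we get $|c-2|=\dist(c,\mathbb Z)\les I/\lambda^2$. If $\theta<2$ then $\theta=0$, and this happens on a set of measure $O(I)$. Since $|\theta-2|=(\theta-2)+2(\theta-2)_-$, it follows that
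\begin{equation}\label{Kcol}
\int_{D_\lambda(y)}K\les I .
\end{equation}

Cover the separated and collapsed points of $D_r$ by discs $D_{s(y_i)}(y_i)$, centered at such points, so that the discs of one fifth the radius are disjoint. If $x\in Z_{4s(y_i)}(y_i)$, then $s(y_i)$ equals $\lambda$ or is within a factor two of $|w(x)|$. Hence these sets have bounded overlap. They lie in $Z_{r+C\ve}$, and $a(r+C\ve)\les a$. By Lemma \ref{basic}(b), the sum of the terms \eqref{Ksep} is at most
$$
Ca\int_0^\infty\min(\delta,\lambda/b)^2\,db+C\ve^3\les\delta\lambda a .
$$
The sum of the terms \eqref{Kcol} is at most $C(\delta\lambda a+(\delta\lambda a)^{1/2}a+\ve^{9/4})$. As $\ve^{9/4}\ll\lambda^2\le a^2$, the lemma follows.
\end{proof}

Put $Y=\{|\theta-2|\ge\frac14\}$. Off $Y$, each fiber consists of two points $x_\pm$ with $\pm\nu(x_\pm)>\frac12$. On $Y$ we have
\begin{equation}\label{Y}
1+[1]\les K .
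\end{equation}

We now blow up the slopes rather than the heights. Let $y_k\in\Sp^2$, and assume that either $\lambda\ll r\ll1$ or $r=1$. Put $a=a(r)$, and note that $\eta=a/r\to0$. We use a stereographic coordinate $\zeta\in\C$ centered at $y_k$, scaled so that the metric at $\zeta=0$ is $r^2|d\zeta|^2$. We pull back all objects and normalize them as follows.
\begin{itemize}
\item The one-forms $-[1_\pm\nu p]$ and $\nabla f$ are divided by $a$. We write $\xi_1d\zeta_1+\xi_2d\zeta_2$ as $\xi_1-i\xi_2$, and obtain complex functions $\xi^k_\pm$ and $\xi^k_0$.
\item The tensor $T$ is divided by $a^2$, and $Q_k=2(T_{11}-iT_{12})$.
\item The measure $m$ is divided by $a$, and the measure with density $\theta-2$ is divided by $a^2$. This gives $\hat m_k$ and $\kappa_k$.
\end{itemize}
Then \eqref{stress} reads
\begin{equation}\label{hopf}
\bar\partial Q_k=2\,\partial\kappa_k+F_k .
\end{equation}
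Locally $|F_k|$ is bounded by $Cra^{-2}$ times the pullback of the measure with density $[|H||n'|]+|\theta-2|$. We denote the Cauchy transform by $\Ca$, so that $\partial\Ca\delta_0=-1/(\pi\zeta^2)$.

\begin{lem}\label{slopes}
For a subsequence the following hold.
\begin{itemize}
\item[(a)] $\xi_\pm^k\to\xi_\pm$ and $\xi_0^k\to\xi_0$ in $L^1_{loc}$. The rescaled forms $\pm\nabla U_\pm$ converge to $\xi_\pm$, and the rescaled function $[|p|]$ converges to $|\xi_+|+|\xi_-|$, in $L^1_{loc}$.
\item[(b)] $\hat m_k$, $\kappa_k$ and $F_k$ converge to measures $\hat m$, $\kappa$ and $F$, and $\kappa$ is purely atomic. On every disc,
$$
(\xi_++\xi_0)^2+(\xi_-+\xi_0)^2-2\,\partial\Ca\kappa-\Ca F
$$
agrees almost everywhere with a holomorphic function. Here $\kappa$ and $F$ are restricted to a larger disc.
\item[(c)] If $r\to0$, then $F=0$, $\xi_0=0$, $\xi_+=-\xi_-=:\xi$, $2\bar\partial\xi=\hat m$, and $\int_{|\zeta|<R}|\xi|\les R^{5/4}$ for $R\ge1$.
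\end{itemize}
\end{lem}

\begin{proof}
We work on a fixed disc in $\C$. Let $K_k$ be $K$ rescaled like $\theta-2$. By Lemma \ref{defect} it is bounded in $L^1$, and it tends to zero if $a\gg\lambda$. In any case, for each $\delta$ it has integral $O(\delta^{1/2})$ outside a bounded number of discs whose radii tend to zero.

Let $e_k$ be $[\psi^2|p|]$, rescaled like a one-form. Off $Y$ we have $e_k^2\les K_k$, so there $e_k\to0$ in $L^{3/2}$. By \eqref{Y}, the rescaled set $Y$ has measure tending to zero. Also by \eqref{Y}, the function $e_k$ and the rescaled $[|p|]$ have integral $O(\eta)$ over $Y$. The rescaled function $[|n'|^2|\nabla f|]$ has integral $O(\eta)$ as well. By \eqref{divcurl}, $\xi^k_\pm$ differs from the rescaled gradient $\pm\nabla U_\pm$ by at most $e_k$, and
$$
2\bar\partial\xi_\pm^k=\pm\hat m_k+F_k^\pm+\partial_1\alpha_1+\partial_2\alpha_2 .
$$
Here $F_k^\pm$ comes from $\Delta_\Sigma w$ and has mass $O(\ve r/a)$. Each $\alpha_j$ is the sum of a term tending to zero in $L^{3/2}$ and a term which is $O(\eta)$ in $L^1$.

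We apply Lemma \ref{dbar}. The holomorphic parts are bounded in $L^{1/2}$, hence they subconverge. Thus $\xi^k_\pm=\xi'_k+\xi''_k$, where $\xi'_k$ converges in $L^{3/2}_{loc}$ and $|\{|\xi_k''|>b\}|\les\eta/b$ for all $b>0$. Off $Y$ we have $|\xi^k_\pm|\les1/\eta$. So the integral of $|\xi_k''|$ is at most $C\eta|\log\eta|+o(1)$, and $\xi_\pm^k$ converges in $L^1_{loc}$.

Off $Y$, the rescaled vectors $\mp p(x_\pm)$ differ from $\xi^k_\pm$ by $O(e_k)$. This is also true if $w$ has the wrong sign at $x_\pm$, since then $\psi^2\ge2$ there. Likewise the rescaled $[|p|]$ equals $|\xi_+^k|+|\xi_-^k|+O(e_k)$. This proves (a). It also shows that $Q_k$ converges in measure to $(\xi_++\xi_0)^2+(\xi_-+\xi_0)^2$.

Up to an error $O(\delta^{1/2})$ in $L^1$, the measure $\kappa_k$ concentrates at finitely many points. Therefore $\kappa$ is atomic, and the weak type estimate shows that $\partial\Ca\kappa_k\to\partial\Ca\kappa$ in measure. Now apply Lemma \ref{dbar} to \eqref{hopf}. The holomorphic parts are again bounded in $L^{1/2}$, because $[|n'|^2]\le[|n'|]^2$. This gives (b).

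If $r\to0$, then $F_k$, $F_k^\pm$ and $\xi^k_0$ tend to zero, since $a\ge\ve r^{1/4}$. The growth bound comes from Lemma \ref{basic}(b). It forces the entire function $\xi_++\xi_-$ to vanish.
\end{proof}

\begin{pro}\label{key}
We have $\lambda\les\ve/L$.
\end{pro}

\begin{proof}
Suppose that $\lambda\gg\ve/L$ along a subsequence. At a $\delta$-neck point, \eqref{neckpoint} and \eqref{jensen} would give $C\ve\ge M(y,\rho)\ge c_\delta\lambda L$. So for each $\delta$ there are eventually no $\delta$-neck points.

By the minimality of $\lambda$ there are $y_k$ and $r\ge\lambda/2$ with
\begin{equation}\label{saturate}
\frac1r\int_{Z_r(y_k)}|n'|\,d\mu\ge\frac12\,a(r).
\end{equation}
The left side is $O(\ve)$ for $r\ge\ve$, hence $r\to0$. If $r\les\lambda$, Lemma \ref{defect} gives $\int_{Z_r}|n'|^6d\mu=o(\lambda^2)$, which contradicts \eqref{saturate}. Thus $\lambda\ll r\ll1$, and Lemma \ref{slopes} applies. By Lemma \ref{defect} we have $\kappa=0$. Then $\xi^2$ is entire, and the growth bound yields $\xi=0$. This contradicts \eqref{saturate} and Lemma \ref{slopes}(a).
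\end{proof}

From now on $\lambda$ is comparable to $\ve/L$. In particular \eqref{Ktotal} gives
\begin{equation}\label{holes}
\int_{\Sp^2}|\theta-2|\les\ve^2L^{-1/2}.
\end{equation}
The next lemma expresses that necks repel each other.

\begin{lem}\label{atom}
If $\lambda\ll r\les\rho$, then $\hat m$ is a multiple of a single Dirac mass. If $\hat m\ne0$, then for some $\delta$ there are $\delta$-neck points within distance $O(r)$ of $y_k$.
\end{lem}

\begin{proof}
Now $a(Rr)/\lambda\to1$ for every $R$, so $\hat m$ and $\kappa$ are finite. Lemma \ref{slopes} and Liouville's theorem give $\xi=\frac12\Ca\hat m$ and $\xi^2=\partial\Ca\kappa$. This means
$$
\Big(\int\frac{d\hat m(\zeta')}{\zeta-\zeta'}\Big)^2=-4\pi\sum_{\zeta'}\frac{\kappa(\{\zeta'\})}{(\zeta-\zeta')^2}\qquad\mbox{almost everywhere}.
$$
We dilate this identity about any point $\zeta'$, and also about infinity. Both sides converge in measure; the tail of the series is controlled by the weak type estimate. We obtain $\hat m(\{\zeta'\})^2=-4\pi\kappa(\{\zeta'\})$ and $\hat m(\C)^2=-4\pi\kappa(\C)$. Hence $\hat m(\C)^2=\sum\hat m(\{\zeta'\})^2$, and as $\hat m\ge0$ the first claim follows. If $\hat m\neq0$ then $\kappa\ne0$, and Lemma \ref{defect} gives the second claim.
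\end{proof}

\section{Construction of the Catenoid Necks}

We first identify the limit of the thickness.

\begin{lem}\label{thickness}
For a subsequence, $M(\cdot,\rho)/2\ve$ converges uniformly to a function $u\ge0$ in $C^{0,1/5}(\Sp^2)$, and $m/\ve$ converges to a measure $m_0$ without atoms. Moreover
$$
U_\pm/\ve\to u\ \mbox{ in }L^1(\Sp^2),\qquad\int(w/\ve-\nu u)^2\,d\mu\to0 .
$$
\end{lem}

\begin{proof}
For fixed $r$, the function $M(\cdot,r)/\ve$ has Lipschitz constant $O(1/r)$. By Lemma \ref{basic}(c) it differs from $M(\cdot,\rho)/\ve$ by $O(r^{1/4})+o(1)$. This gives $u$. Lemma \ref{basic}(b) gives $m_0(D_r)\les r^{1/4}$.

The functions $U_\pm/\ve$ are bounded in $L^\infty$ and in $BV$, so they subconverge in $L^1$. By \eqref{Y} the area of $\Sigma$ over $Y$ tends to zero. Let $y\notin Y$. If $y$ is separated, then $\pm w(x_\pm)=U_\pm(y)=bs+O(\delta^2\ve)$. Otherwise all these numbers are at most $C_\delta\lambda=o(\ve)$ in absolute value. Thus $U_+/\ve$ and $U_-/\ve$ have the same limit $\tilde u$, and $w/\ve-\nu\tilde u\to0$ in $L^2(\mu)$. Then $M(y,r)/2\ve\to\int\chi_{y,r}\tilde u$ for fixed $r$, so $\tilde u=u$.
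\end{proof}

\begin{pro}\label{necks}
{\rm(a)} Suppose that $u>0$ on $\Sp^2$, and let $g$ be the genus of $\Sigma$. Then $\Sigma$ consists of two sheets joined by $g+1$ necks over points $y^i$. After scaling by $L/(\ve u(y^i))$, the necks converge to vertical catenoids of waist radius one, uniformly in $i$. Furthermore
\begin{equation}\label{count}
\frac1L\sum_{i}\delta_{y^i}\to\frac{m_0}{2\pi u}.
\end{equation}
{\rm(b)} In general, the part of $\Sigma$ over any open set with closure in $\{u>0\}$ has genus $O(L)$.
\end{pro}

\begin{proof}
We work over a fixed compact subset of $\{u>0\}$. Call a sequence $y_k$ \emph{pinched} if $s(y_k)\les\lambda$. By Lemma \ref{bubble}, any sequence in $\spt m$ is pinched.

\emph{Step 1. Pinched sequences are isolated.} Let $y_k$ be pinched. By \eqref{jensen},
\begin{equation}\label{match}
2\ve\,u(y_k)=\frac1\pi\int\log_+\frac{\rho}{\lambda+d}\;dm+o(\ve).
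\end{equation}
Hence $m(D_\rho(y_k))\ge c\lambda$. By Lemma \ref{atom} there are $\delta$-neck points $y'_k$ within distance $O(\rho)$.

We claim that no pinched sequence $q_k$ satisfies $\lambda\ll r\les\rho$, where $r=\dist(q_k,y_k')$. Otherwise blow up at $y_k'$ on the scale $r$. By \eqref{neckpoint} the limit $\hat m$ has an atom at the origin. By Lemma \ref{atom} it has no other mass, so $m(D_{r/2}(q_k))=o(\lambda)$. Now \eqref{jensen} yields
$$
M(y_k',r)\ge c\lambda\log\frac r\lambda-C\lambda,\qquad
M(q_k,4r)\le o(\lambda)\log\frac r\lambda+C\lambda .
$$
This contradicts the trivial bound $M(y_k',r)\les M(q_k,4r)$ and proves the claim. In particular $\dist(y_k,y_k')\les\lambda$. So the claim also holds with $y_k$ in place of $y_k'$, and the bubble $V$ at $y_k$ is of type (b) in Lemma \ref{bubble}.

\emph{Step 2. The bubble is a catenoid.} Let $x_j\in V$ tend to infinity. By Step 1 and a diagonal argument, the corresponding points of $\Sigma_k$ lie over points with $s\gg\lambda$. By Lemma \ref{bubble}, the area ratio in the ball of radius $s$ about them tends to one. By monotonicity and Allard's theorem, $V-x_j$ subconverges smoothly to a plane. This plane is horizontal by \eqref{lambda}.

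Since $V$ is embedded and has density two at infinity, it consists outside a compact set of two minimal graphs whose gradients tend to zero. By Schoen's theorem \cite{Sch} on surfaces with two regular ends, $V$ is a vertical catenoid. (One could also appeal here to the recent classification of Bi \cite{Bi}.)

Let $\tau$ be its waist radius before rescaling. For large $R$ we have $m(D_{R\lambda}(y_k))=2\pi\tau+o(\lambda)$, and by Step 1 there is no further mass in $D_\rho(y_k)$. As $\log(\rho/\lambda)=(1+o(1))L$, equation \eqref{match} gives
\begin{equation}\label{waist}
\tau=(u(y_k)+o(1))\,\ve/L .
\end{equation}

\emph{Step 3. Counting.} Choose a maximal family $y^1,\dots,y^N$ in $\spt m$ with mutual distances at least $\rho$. Steps 1 and 2 apply to arbitrary sequences, so their conclusions hold uniformly in $i$. Every pinched sequence stays within $O(\lambda)$ of the points $y^i$. Since $m(\Sp^2)\les\ve$, we have $N\les L$. In case (a), \eqref{waist} gives \eqref{count}.

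It remains to compute the genus. Put $\ell(x)=\lambda+|w(x)|$. For any $x_k\in\Sigma_k$, the surfaces rescaled by $1/\ell(x_k)$ about $x_k$ subconverge with multiplicity one, either to a catenoid or to two distinct horizontal planes. In case (a) we build a smooth surface $\Sigma'$ of genus $N-1$ which converges smoothly to the same limits. Over the discs $D_{R_k\lambda}(y^i)$, with $R_k\to\infty$ slowly, we take the catenoids. Outside we take the graphs of $f\pm\tilde s$, where $\tilde s$ is obtained from $s$ by a partition of unity, and we interpolate between these pieces. This is possible because, outside the discs, $s$ oscillates by $o(s)$ on the scale $s$.

By Theorem \ref{bizhou} there is $c>0$ such that $\Sigma\cap B_r(x)$ is contractible in $\Sigma\cap B_{2r}(x)$ for all $x\in\Sigma$ and $r\le c\,\ell(x)$. The same is true for $\Sigma'$. We now use a standard argument, see \cite{Pe}. Triangulate both surfaces finely, send each vertex to a nearest point of the other surface, and extend over edges and faces. This gives maps in both directions which move points by $o(\ell)$. Extending in the same way over products with $[0,1]$ shows that both compositions are homotopic to the identity. Hence $g=N-1$.

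In case (b) we carry out the construction over a slightly larger smooth domain. The inclusion of the given part into $\Sigma$ then factors, up to homotopy, through a surface with first Betti number $O(N+1)$. This bounds its genus.
\end{proof}

We note a consequence in case (a). The Euclidean integral $\int|A^\circ|^2=2\W+8\pi(g-1)$ is at most $8\pi(g+1)$. By lower semicontinuity each neck carries at least $8\pi-o(1)$. Therefore
\begin{equation}\label{curvmeasure}
\frac{|A^\circ|^2\,\mathcal H^2\llcorner\Sigma}{8\pi(g+1)}
\quad\mbox{and}\quad\frac1{g+1}\sum_i\delta_{y^i}\quad\mbox{have the same limit }\omega .
\end{equation}

\section{Asymptotics of the energy}

We may assume that $f/\ve\to f_0$ weakly in $W^{2,2}$, that $[H]/2\ve\to h$ as measures, and that
$$
E=\lim\,(\W(\Sigma)-8\pi)/\ve^2\le0
$$
exists. It is finite by \eqref{energy} and \eqref{holes}. A bar denotes the mean value over $\Sp^2$.

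\begin{lem}\label{limit}
We have $h\in L^2$, $\bar u>0$, $\sigma/\ve\to3\bar u/\sqrt2$, and
\begin{equation}\label{homog}
E\ge\int_{\Sp^2}\Big(uh+\frac12h^2\Big),\qquad\Delta u=h+m_0\quad\mbox{on }\{u>0\}.
\end{equation}
\end{lem}

\begin{proof}
By the definition of $f$ we have $[H\nu]/2\ve\to\Delta f_0$. We test $H/\ve$ with $\varphi_1+\nu\varphi_2$, where $\varphi_1,\varphi_2$ are continuous on $\Sp^2$. Using $[\nu]=0$, we get
$$
\lim\ve^{-2}\int H^2\,d\mu\ge2\int\big(h^2+(\Delta f_0)^2\big).
$$
By \eqref{energy}, \eqref{holes} and Lemma \ref{thickness},
\begin{equation}\label{Eformula}
E=\frac14\lim\ve^{-2}\int H^2\,d\mu+\int(f_0\Delta f_0+uh)
\ge\int\Big(uh+\frac12h^2\Big)+\frac12\int\Delta f_0\,(\Delta f_0+2f_0).
\end{equation}
The last integral is nonnegative, and it vanishes only for affine functions.

Our normalization says that $\int e^{2z}d\mu=8\pi$ and $\int e^{3z}y\,d\mu=O(\ve^2)$. Since $[1]=2+O(\ve^2)$ in $L^1$, the function $f_0$ is orthogonal to the affine functions. If $u\equiv0$, then \eqref{Eformula} and $E\le0$ give first $f_0=0$ and then $\int(z^2+H^2)\,d\mu=o(\ve^2)$. This is absurd, so $\bar u>0$. The Euclidean volume is $\int(U_++U_-)+O(\ve^2)=8\pi\bar u\,\ve+o(\ve)$, which gives the limit of $\sigma/\ve$.

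For $\varphi$ supported in $\{u>0\}$ we divide the identity
$$
\int|w|\,\Delta_\Sigma\varphi\,d\mu=2\int\varphi\,dm+\int\varphi\,\sgn(w)\,(H\nu-\Delta_\Sigma f)\,d\mu
$$
by $2\ve$. By Lemma \ref{thickness} we may replace $\sgn w$ by $\nu$. The term with $f$ then drops out because $[\nu]=0$, and the equation follows.
\end{proof}

The next lemma shows that the sheets of a surface with $E<0$ cannot touch in the limit.

\begin{lem}\label{zeros}
If $u$ has a zero, then $E=0$ and the zero set of $u$ lies on a circle.
\end{lem}

\begin{proof}
Let $u(y_0)=0$. We shift $z$ by $\ve f_0(y_0)$ and put $v=f_0-f_0(y_0)$ and $X=u^2+v^2$. We first show that
\begin{equation}\label{decay}
r^{-2}\int_{D_r(y_0)}X=o(r^2|\log r|)\qquad\mbox{as }r\to0 .
\end{equation}
Apply Lemma \ref{slopes} with $r=1$. By \eqref{holes} we have $\kappa=0$. Up to a common factor, $\xi_\pm$ and $\xi_0$ are $\pm\nabla u$ and $\nabla v$. Hence near $y_0$
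$$
|\nabla u|^2\les1+|\nabla v|^2+|\Ca F| .
$$
For Borel sets $B$ we have $|F|(B)^2\les\alpha(B)\alpha'(B)$, where $\alpha$ and $\alpha'$ are the limits of $[H^2]/\ve^2$ and $[|n'|^2]/\ve^2$.

Write $D^j=D_{2^{-j}}(y_0)$, and put $q_j^2=1+16^j\int_{D^j}X$ and $q_j^*=\max_{i\le j}q_i$. The Caccioppoli inequality for $\Delta_\Sigma z=H\nu$ gives $\alpha'(D^{j+1})\les4^{-j}q_j^2$. Since $\alpha$ is finite, it follows that
$$
4^j\int_{D^j}|\Ca F|\les\Big(1+\sum_{i<j}\alpha(D^i\setminus D^{i+1})^{1/2}\Big)q_j^*=o(\sqrt j)\,q_j^* .
$$
Also $4^j\int_{D^j}|\nabla v|^2=o(j)$, because $\nabla v\in W^{1,2}$. Both $u$ and $v$ are continuous and vanish at $y_0$. So the inequalities of Poincar\'e and Young give, for any $\eta>0$,
$$
q_j^*\le o(\sqrt j)+\eta\sum_{i\ge j}2^{j-i}q_i^* .
$$
By H\"older continuity the numbers $\tilde q_j=\sup_{i\ge j}2^{4(j-i)/5}q_i^*$ are finite. They satisfy $\tilde q_j\le o(\sqrt j)+C\eta\,\tilde q_j$. Choosing $\eta$ small proves \eqref{decay}.

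For $s\ge0$ let $\Pi=(\cosh s\,\cosh z-(y\cdot y_0)\sinh s)^{-1}$, and let $\Pi_0$ be its value at $z=0$. The product metric multiplied by $\Pi^2$ is the metric of a round unit $3$-sphere. Therefore
$$
\W=\int\Pi^2\,d\mu+\frac14\int(H-2\,\partial_n\log\Pi)^2\,d\mu .
$$
We expand the first integral for fixed $s$. We have $\Pi^2=\Pi_0^2-z^2\Pi_0^3\cosh s+O(z^4)$, $\int_{\Sp^2}\Pi_0^2=4\pi$ and $[1]=\theta+\frac12[|n'|^2]$. Moreover $|n'|^2=\frac12\Delta_\Sigma z^2-zH\nu$, and direct computation gives
$$
\tfrac14\Delta\Pi_0^2-\Pi_0^3\cosh s=-\tfrac32\Pi_0^4+\Pi_0^3\cosh s-\tfrac12\Pi_0^2
=-\tfrac12\partial_s(\Pi_0^3\sinh s)-\tfrac12\Pi_0^2 .
$$
For the second integral we use lower semicontinuity, together with $[z\nu]/2\ve\to u$ and $[n']/2\ve\to-\nabla u$. In view of \eqref{holes}, the result is
\begin{equation}\label{liyau}
E\ge J(s)-\partial_s\int X\,\Pi_0^3\sinh s-\int\Pi_0^2\,(X+v\Delta v+uh),
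\end{equation}
where
$$
J(s)=\frac12\int\big(h+2\Pi_0(u\cosh s+(\nabla u\cdot y_0)\sinh s)\big)^2 .
$$

We average \eqref{liyau} over $s\in[0,S]$ and let $S\to\infty$. With $r=e^{-S}$ and $d=\dist(\cdot,y_0)$, we have $\Pi_0^3\sinh s\les r^2(r+d)^{-6}$ at $s=S$, and $\int_0^S\Pi_0^2\,ds\les(r+d)^{-2}$. By \eqref{decay},
$$
\int\frac{r^2X}{(r+d)^6}=o(S),\qquad\int\frac{X}{(r+d)^4}=o(S^2).
$$
Since $h$ and $\Delta v$ are in $L^2$, the averages of the last two terms in \eqref{liyau} tend to zero. Thus $E=0$, and $J(s_i)\to0$ for some sequence $s_i\to\infty$. By Fatou's lemma,
$$
h(y)\,(1-y\cdot y_0)+2u(y)+2\nabla u(y)\cdot y_0=0\qquad\mbox{for almost all }y.
$$
Fix a point $y$ with $u(y)>0$ at which this holds for a countable dense set of zeros $y_0$. Since $\nabla u(y)\perp y$, it is a nontrivial affine equation for $y_0$. Hence all zeros lie in one plane.
\end{proof}

Inequality \eqref{ineq} now follows. If it failed, there would be surfaces with $(8\pi-\W)/\sigma^2\to\infty$. These are connected and have $\sigma\to0$. But by Lemma \ref{limit} a subsequence of the quotients converges to the finite number $D=-2E/(9\bar u^2)$.

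Next consider any sequence with $D>0$. By Lemma \ref{zeros} we have $u>0$, so Proposition \ref{necks}(a) applies. Also $m_0\ne0$, since otherwise \eqref{homog} gives $E\ge\frac12\int\Delta u(\Delta u+2u)\ge0$. We divide $u$, $h$ and $m_0$ by $\bar u$, which amounts to replacing $\ve$ by $\sqrt2\,\sigma/3$. Using \eqref{count} and $L/|\log\sigma|\to1$, we arrive at the following statement. It does not assume minimality.

\begin{pro}\label{structure}
Let $\sigma(\Sigma_k)\to0$ and $(8\pi-\W(\Sigma_k))/\sigma(\Sigma_k)^2\to D>0$. Then a subsequence satisfies {\rm(2)}, {\rm(3)} and {\rm(4)} of Theorem \ref{main}. Moreover $m_0=2\pi t\,u\,\omega$, $h=\Delta u-m_0\in L^2$, and
$$
D\le-\frac{8\pi}9\,\E,\qquad\mbox{where}\quad\E=\frac1{4\pi}\int_{\Sp^2}\Big(uh+\frac12h^2\Big).
$$
\end{pro}

To estimate $\E$ we use the M\"obius group. When the center of an inversion approaches $\Sigma$, the isoperimetric ratio of the image tends to one, see \cite{KM}. Hence $\beta_g$ is nonincreasing, and every surface has a M\"obius image with least ratio. We call this image \emph{balanced}. Varying by the conformal fields $|x|^2c-2(x\cdot c)x$ shows that a balanced surface has the same barycenter as the region it encloses. For a balanced sequence this gives $\int u\,y=0$.

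Let $u_j,h_j,m_j$, $j\ge1$, be the components of $u,h,m_0$ in the spherical harmonics of degree $j$. Put $\Lambda_j=j(j+1)$ and $\bar m=m_0(\Sp^2)/4\pi$. Norms and products are taken in $L^2$ of the uniform probability measure. We have $\bar u=1$, $\bar h=-\bar m$ and $m_j=-\Lambda_ju_j-h_j$. For a balanced sequence $u_1=0$, and so
\begin{equation}\label{modes}
\E=-\bar m+\frac12\bar m^2+\frac12\|m_1\|^2+\sum_{j\ge2}\Big((u_j,h_j)+\frac12\|h_j\|^2\Big).
\end{equation}

\begin{lem}\label{bounds}
In Proposition \ref{structure} the following hold.
\begin{itemize}
\item[(a)] If the sequence is balanced, then $D\le16\pi/27$.
\item[(b)] If it is balanced and $t<4\sqrt6-8$, then $D\le\frac\pi9t(4-t)$. Equality implies that $u\equiv1$ and that $\omega$ is uniform.
\item[(c)] If $\omega$ is uniform, then $D\le\frac\pi9t(4-t)$. Equality implies that $u\equiv1$.
\end{itemize}
\end{lem}

\begin{proof}
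(a) For given $m_j$, the $j$-th term of the sum in \eqref{modes} is at least $-\|m_j\|^2/(2\Lambda_j(\Lambda_j-2))$. With the Legendre polynomials $P_j$ we have
$$
\|m_j\|^2=\frac{2j+1}{16\pi^2}\iint P_j(y\cdot y')\,dm_0(y)\,dm_0(y'),
$$
and for $-1\le x\le1$
$$
\sum_{j\ge2}\frac{(2j+1)P_j(x)}{\Lambda_j(\Lambda_j-2)}
=\frac{1-x}2\log\frac{1-x}2+\frac14+\frac x{12}\le\frac14+\frac x{12}.
$$
So the sum in \eqref{modes} is at least $-\frac18\bar m^2-\frac1{72}\|m_1\|^2$. Hence $\E\ge-\bar m+\frac38\bar m^2\ge-\frac23$.

(b) Since $\int u^{-1}dm_0=2\pi t$, the Cauchy Schwarz inequality gives
$$
\frac{2\bar m^2}t\le\frac1{4\pi}\int u\,dm_0=\bar m-\sum_{j\ge2}\big(\Lambda_j\|u_j\|^2+(u_j,h_j)\big).
$$
We multiply this by $\alpha=1-t/2$ and combine it with \eqref{modes}. This yields
\begin{align*}
\E\ge{}&-\frac{t(4-t)}8+\frac{4-t}{2t}\Big(\bar m-\frac t2\Big)^2+\frac12\|m_1\|^2\\
&+\sum_{j\ge2}\Big(\alpha\Lambda_j\|u_j\|^2+(1+\alpha)(u_j,h_j)+\frac12\|h_j\|^2\Big).
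\end{align*}
The assumption on $t$ means $5-2\sqrt6<\alpha<1$, and hence $(1+\alpha)^2<12\alpha\le2\alpha\Lambda_j$. So all the quadratic forms in the sum are positive definite.

(c) Now $m_0$ has density $\frac t2u$, and
$$
\E=-\frac{t(4-t)}8+\frac12\sum_{j\ge1}\Big(\Lambda_j+\frac t2\Big)\Big(\Lambda_j+\frac t2-2\Big)\|u_j\|^2 .
$$
All coefficients in the sum are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have already shown \eqref{ineq}. Proposition \ref{comparison} with $t=4$ gives $D\ge\Psi(4)$, which is the lower bound in (1). Proposition \ref{structure} then gives (2), (3) and (4). Passing to balanced images preserves $\W$ and does not increase $\sigma$, so Lemma \ref{bounds}(a) gives the upper bound. Finally $\Psi(4)>\frac{4\pi}9\ge\frac\pi9t(4-t)$ for all $t$, and (5) follows from Lemma \ref{bounds}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
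Part (a) follows from Propositions \ref{comparison} and \ref{structure}. The inequality $\Psi(t)>\frac\pi9t(4-t)$ is equivalent to $t^2>(16\log2-8)(4-t)$, which holds for $t\ge2.3$. With Lemma \ref{bounds}(c) this proves (c).

If $t\in\{0,\infty\}$, then $D=0$ by Proposition \ref{structure}. If $t=\infty$, then $u$ has a zero by \eqref{count}. Now (d) follows from Lemma \ref{zeros} and Proposition \ref{necks}(b).

For (b) write $\Sigma_k=\Phi_k(\Sigma_k')$, where $\Phi_k$ is a M\"obius transformation and $\Sigma_k'$ is balanced and normalized. Its ratio $\sigma_k'\le\sigma_k$ is comparable to $\sigma_k$, by \eqref{ineq} and $D>0$. So the new sequence has the same $t$. Let $D'$ be its limit quotient. Proposition \ref{comparison} and Lemma \ref{bounds}(b) give
$$
\frac\pi9\,t(4-t)\le D\le D'\le\frac\pi9\,t(4-t).
$$
Thus $\sigma_k'/\sigma_k\to1$. The new sequence has constant limit thickness and uniformly distributed necks.

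The first measure in \eqref{curvmeasure} is M\"obius invariant, and for both sequences its limit has no atoms. A divergent sequence of M\"obius transformations would push it to a Dirac mass. Hence $\Phi_k$ subconverges to some $\Phi$, and $\Phi(\Sp^2)=\Sp^2$. Let $|\Phi'|$ be the conformal factor. The mean value of $|\Phi'|^2$ over $\Sp^2$ is one. The mean value of $|\Phi'|^3$ is $\lim|\Omega_k|/|\Omega_k'|$, which is also one. So $|\Phi'|=1$ on $\Sp^2$, and $\omega$ is uniform. Lemma \ref{bounds}(c) gives $u\equiv1$.
\end{proof}

\section{Appendix 1}

Here we collect three tools. The first is due to White \cite{Wh} and the second to Bi and Zhou \cite{BZ}. We state them in the form in which they are used.

\begin{thm}\label{white}
Let integral varifolds $V_i$ converge to $V$ with locally bounded first variation. Suppose that their associated mod $2$ flat chains have no boundary. Then these chains converge to the mod $2$ chain associated to $V$.
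\end{thm}

\begin{thm}\label{bizhou}
For every $\eta>0$ there is $\eta'>0$ with the following property. Let $\Sigma\ni0$ be a properly embedded surface in a neighborhood of the closed unit ball $B_1\subset\R^3$. Suppose that $|\Sigma\cap B_1|\le(1+\eta')\pi$ and $\int_{\Sigma\cap B_1}|\vec H|^2\le\eta'$. Then there is a conformal, $(1+\eta)$-bi-Lipschitz map from the unit disc into $\Sigma$ whose image contains $\Sigma\cap B_{1-\eta}$. It is $\eta$-close in $W^{2,2}$ to an isometric embedding of the disc as a flat disc.
\end{thm}

The Cauchy transform $\Ca$ is convolution with $1/(\pi\zeta)$. It is compact from finite measures to $L^q_{loc}$ for $q<2$. Its first derivatives are Calder\'on Zygmund operators, which we understand as functions defined almost everywhere. They are bounded on $L^q$ for $1<q<\infty$, and they map finite measures to weak $L^1$.

\begin{lem}\label{dbar}
Let $\bar\partial\xi=\partial_1\alpha_1+\partial_2\alpha_2+F$ in the unit disc, where $\xi,\alpha_j\in L^1$ and $F$ is a finite measure. Extend the data by zero. Then almost everywhere
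$$
\xi=\partial_1\Ca\alpha_1+\partial_2\Ca\alpha_2+\Ca F+\xi^*,\qquad\mbox{with $\xi^*$ holomorphic}.
$$
Suppose in addition that $\xi$ is real, and let $c=\int\varphi\,\xi$ for a test function $\varphi$ with integral one. Then on any smaller disc, for all $b>0$,
$$
|\{|\xi-c|>b\}|\le CI/b,\qquad I=\|\alpha_1\|_{L^1}+\|\alpha_2\|_{L^1}+\|F\|,
$$
where $C$ depends on $\varphi$ and on the disc.
\end{lem}

\begin{proof}
The formula holds for distributions, by Weyl's lemma. Mollifying it and using the weak type estimate gives it almost everywhere. If $\xi$ is real, testing the distributional formula shows that ${\rm Im}\,\xi^*=O(I)$ locally and that $\int\varphi\,\xi^*=c+O(I)$. Hence $\xi^*=c+O(I)$ locally, and the weak type estimate gives the claim.
\end{proof}

\section{Appendix 2}

We finally construct the comparison surfaces.

\begin{pro}\label{comparison}
Let $\sigma_k\to0$ and $(g_k+1)/|\log\sigma_k|\to t\in(0,\infty)$. Then
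$$
\liminf\frac{8\pi-\beta_{g_k}(\sigma_k)}{\sigma_k^2}\ge\Psi(t).
$$
If $t<2$, the lower limit is also at least $\frac\pi9t(4-t)$.
\end{pro}

\begin{proof}
In this proof $\ve$ is a fixed multiple of $\sigma_k$. We put $L=|\log\ve|$ and $N=g_k+1$. Recall that $\Delta\log|y-y^i|=2\pi\delta_{y^i}-\frac12$ on $\Sp^2$. We choose points $y^i$, radii $\tau_i=(1+o(1))\ve/L$ and a function $U$ in two ways. In both cases we arrange that, in normal coordinates $\zeta$ at $y^i$ and for $d=|\zeta|\le\ve^{1/4}$,
\begin{equation}\label{expansion}
U=\tau_i\log\frac{2d}{\tau_i}+b_i\cdot\zeta+O(\ve L^Cd^2),\qquad\max_i|b_i|=o(\ve).
\end{equation}
The error term may be differentiated twice.

\emph{Necks on the equator.} Let the $y^i$ be equally spaced on $\{y_3=0\}$. Put $B=2t/(4+t)$ and $A=t/2-B>0$. Let $\tau_i=\tau$ be the small solution of $\tau\log(2/(N\tau))=\ve$, and set
$$
U=\ve+\ve A\big(|y_3|-\log(1+|y_3|)\big)+\tau\sum_i\log|y-y^i| .
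$$
The second term is of class $C^2$. Since $\prod_{j\ne i}|y^i-y^j|=N$, we have \eqref{expansion}, and $b_i=0$ by symmetry. The mean of $\log|y-\cdot\,|$ over the equator is $\frac12\log(1+|y_3|)$. Hence $U/\ve\to u$ in $L^2$, and $\Delta U/\ve\to h$ uniformly off the points $y^i$, where
$$
u=1+A|y_3|+B\log(1+|y_3|),\qquad h=-2A|y_3|-B .
$$
With $c=\frac32-2\log2$, integration gives
\begin{equation}\label{ring}
\bar u=1+\frac t4-cB,\qquad\E=-\frac t2+cB^2,\qquad-\frac{8\pi}9\,\frac{\E}{\bar u^2}=\Psi(t).
\end{equation}

\emph{Uniformly distributed necks, $t<2$.} Take equidistributed points with mutual distances at least a fixed multiple of $N^{-1/2}$. The function $\Gamma(y,y')=\log|y-y'|-\log2+\frac12$ has mean value zero, and $|\Gamma|$ has mean value $1/e$. Put
$$
U=\ve+\sum_i\tau_i\,\Gamma(\cdot,y^i),\qquad\tau_i=(1+\eta_i)\,\ve/L .
$$
Because the points are separated, the averages over $j\ne i$ of $\Gamma$, $|\Gamma|$, $\nabla\Gamma$ and $|\nabla\Gamma|$ at $(y^i,y^j)$ converge to the mean values, uniformly in $i$. The constant term in \eqref{expansion} is correct if
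$$
\tau_i\log\frac2{\tau_i}=\ve+\sum_{j\ne i}\tau_j\,\Gamma(y^i,y^j).
$$
For $\max|\eta_i|\le\frac12$ this system has the form $\eta_i=L^{-1}\sum_{j\ne i}\eta_j\Gamma(y^i,y^j)+o(1)$. As $t/e<1$, Brouwer's theorem gives a solution with $\max|\eta_i|\to0$. Then \eqref{expansion} holds, and the limits are
\begin{equation}\label{uniform}
u=1,\qquad h=-\frac t2,\qquad-\frac{8\pi}9\,\frac{\E}{\bar u^2}=\frac\pi9\,t(4-t).
\end{equation}

\emph{Gluing.} Near $y^i$ we replace $U$ by
$$
\hat U=(1-\varphi)\,\tau_i\arcosh(d/\tau_i)+\varphi\,U .
$$
Here $\varphi$ is a function of $L^{-1}\log d$, which vanishes for $d\le\ve^{1/2}$ and equals one for $d\ge\ve^{1/4}$. Thus $|\nabla^j\varphi|\les L^{-1}d^{-j}$. If $y^i$ is the point nearest to $y$, then $U(y)=\ve u(y)+\tau_i\log d+o(\ve)$ uniformly. Since $u\ge1$, we get $\hat U>0$ for $d>\tau_i$. So the graphs $z=\pm\hat U$ form an embedded $C^2$ surface $\Sigma$ of genus $N-1$.

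We claim that $H=\ve h+o(\ve)$ in $L^2(\mu)$. For $d\le\ve^{1/2}$ we have
$$
H=\frac1{\sin d}\Big(\frac{\tau_i\sin d}{d}\Big)'=O(\tau_i),
$$
on a set of total area $O(N\ve)$. For $d\ge\ve^{1/2}$ we have $|H-\Delta\hat U|\les|\nabla\hat U|^2|\nabla^2\hat U|\les\ve^3L^Cd^{-4}$, which is $o(\ve)$ in $L^2$. On the gluing annuli \eqref{expansion} gives $|\Delta\hat U|\les|b_i|/(Ld)+\ve L^C$. The squares of these terms have total integral $O(N\max|b_i|^2/L)+o(\ve^2)=o(\ve^2)$. This proves the claim.

Moreover $\int|\theta-2|\les\sum\tau_i^2+\ve^3L^C=o(\ve^2)$. Therefore \eqref{energy} gives
$$
\W(\Sigma)=8\pi+4\pi\E\,\ve^2+o(\ve^2),\qquad\mbox{while}\qquad\sigma(\Sigma)=\frac3{\sqrt2}\,\bar u\,\ve+o(\ve).
$$
Both expansions persist under smooth approximation in $C^2$. Take $\ve=(1-\eta)\sqrt2\,\sigma_k/(3\bar u)$ with $\eta>0$ small. Then $\sigma(\Sigma)\le\sigma_k$ for large $k$, and hence $\beta_{g_k}(\sigma_k)\le\W(\Sigma)$. Letting $\eta\to0$, the proposition follows from \eqref{ring} and \eqref{uniform}.
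\end{proof}

\end{document}
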